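# COMPLEMENTS OF REGULARITY AT MOST FOUR

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dual complex of a log Calabi–Yau pair is a quotient of a sphere by a finite group whenever the complex has dimension at most four. This covers all five-dimensional pairs, with arbitrary log canonical singularities. The main step holds in every dimension: the orbifold fundamental group of the dual complex is finite, and its coverings come from quasi-étale covers of the pair.

**Contents.** 1. Introduction. 2. Inductive coverings. 3. Local coverings. 4. Global coverings. 5. Exceptional points. 6. Classification in regularity at most four.

## 1. Introduction

We work over $\mathbb C$. A *log Calabi–Yau pair*, or a global complement, is a projective log canonical pair $(X,B)$ with $K+B\sim_{\mathbb Q}0$. Shokurov [Sh, §7] attached to it a space $R(X,B)$, now called the *dual complex*. Its dimension is the *regularity* $\operatorname{reg}(X,B)\le\dim X-1$. Definitions are recalled in Section 2. For 3-folds, Shokurov observed that $R(X,B)$ is a manifold with boundary. In higher dimensions it has singularities.

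**1.1. Example.** Let $\iota$ invert the first four coordinates of $(\mathbb P^1)^5$. Let $X$ be the quotient by $\iota$, and $B$ the image of the toric boundary. Then $K+B\sim0$, and $R(X,B)=S^4/\iota$ is the suspension of $\mathbb{RP}^3$. This space is simply connected. The double cover by the sphere can be detected only after the two singular points are removed.

**1.2. Example.** Take the connected sum of two such suspensions. It is a simply connected rational homology sphere, and each of its links is $S^3$ or $\mathbb{RP}^3$. So it satisfies the restrictions on dual complexes proved in [KX, Theorem 2]. However, the complement of its four singular points has infinite fundamental group $\mathbb Z/2*\mathbb Z/2$. We will see that no such space is the dual complex of a log Calabi–Yau pair.

The following problem goes back to Kontsevich.

**1.3. Conjecture** (Kollár–Xu [KX, Question 4]). The dual complex of a log Calabi–Yau pair of regularity $r\ge0$ is $S^r/G$ for a finite group $G\subset O(r+1)$.

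**1.4. Main Theorem.** *Let $(X,B)$ be a log Calabi–Yau pair of any dimension and of regularity $r$, where $0\le r\le4$. Then $R(X,B)$ is homeomorphic to a quotient of $S^r$ by a finite group $G$. More precisely:*

1. *If $r\le3$, one can take $G\subset O(r+1)$.*
2. *If $r=4$, then $R(X,B)=\Sigma/G$, where $\Sigma$ is a PL manifold homeomorphic to $S^4$ and $G$ acts piecewise linearly.*

*In particular, this applies to every non-klt log Calabi–Yau pair of dimension at most five.*

**1.5. Definition.** Let $(X,B)$ be dlt, of regularity $r\ge2$. We write $R^\circ(X,B)$ for the complement of the $(r-3)$-skeleton in $R(X,B)$. It is a connected manifold, possibly with boundary. We regard $\pi_1(R^\circ(X,B))$ as the orbifold fundamental group of the dual complex.

The next result has no upper restriction on dimension or regularity.

**1.6. Covering Theorem.** *Let $(X,B)$ be a dlt log Calabi–Yau pair of regularity at least two. Then $G=\pi_1(R^\circ(X,B))$ is finite. There is a quasi-étale Galois cover $(X',B')\to(X,B)$ with group $G$ such that $R^\circ(X',B')\to R^\circ(X,B)$ is the universal covering.*

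In the closed orientable case we also get the homotopy type predicted by Conjecture 1.3.

**1.7. Corollary.** *Suppose that $r=4$ and $H^4(R(X,B),\mathbb Q)\ne0$. The second condition holds, for instance, if $\dim X=5$ and $K+B\sim0$. Then one of the following holds.*

- *$R(X,B)$ is homeomorphic to $S^4$.*
- *$R(X,B)$ has exactly two non-manifold points, and it is homotopy equivalent to the suspension of $S^3/G$ for a finite group $G\subset SO(4)$ acting freely on $S^3$.*

The Main Theorem also gives a substitute for Shokurov's manifold property in the local case.

**1.8. Corollary.** *Let $X\to Z$ be a projective morphism and $(X,B)$ a dlt pair with $K+B\sim_{\mathbb Q}0$ over $Z$. Suppose that $\lfloor B\rfloor$ lies over a closed point and that the regularity is at most five, as it is when $\dim X\le6$. Then $R(X,B)$ is locally homeomorphic to a quotient of a Euclidean space by a finite group.*

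**1.9. Remark.** Kollár and Xu answered their question for $\dim X\le4$, and for $\dim X=5$ when the pair has simple normal crossings [KX]. In every dimension they proved vanishing of the intermediate rational cohomology. They also proved the analogue of Theorem 1.6 for the profinite completion of the ordinary group $\pi_1(R(X,B))$; Braun's theorem [Br] makes the completion unnecessary.

Later results assume additional geometry. They concern certain Mori fibre spaces [Ma], character varieties [MMS], or pairs of small birational complexity whose dual complex is already a manifold [MM]. See [Mo] and [Su] for recent discussions. To our knowledge, the case of singular five-dimensional pairs was open.

**1.10. Remark.** We do not prove all of Conjecture 1.3. For $r=4$ we do not show that the action is orthogonal, or that $\Sigma$ has the standard PL structure. For $r\ge5$, Theorem 1.6 reduces the question of being a finite quotient of a sphere to the case of simply connected $R^\circ$, and we do not settle that case.

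Here is the plan. Given a covering of $R^\circ$, induction on dimension produces a covering of the divisor $\lfloor B\rfloor$ away from a subset of codimension four in $X$ (Section 2). We extend it to $X$ in Section 4. As in [KX], this uses a Lefschetz theorem on a model where the boundary is relatively ample. The extension could acquire branch divisors, and a purity lemma in Section 3 excludes them.

For $r=4$, the only singularities that can remain on the universal cover are cones over the Poincaré homology sphere. Gauge theory excludes these (Section 5). The Main Theorem and its corollaries are proved in Section 6.

## 2. Inductive coverings

A *covering* is a topological covering map. A *cover* is a finite morphism of normal varieties. Its source may be disconnected, but every component must dominate. A cover is *quasi-étale* if it is étale in codimension one, and then it is étale over the smooth locus. We write $a(P)$ for the log discrepancy of a divisor $P$ over the pair under discussion.

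Let $(X,B)$ be a dlt log Calabi–Yau pair, and put $D=\lfloor B\rfloor$. A *stratum* is an irreducible component of an intersection of one or more components of $D$. Strata are normal, and the pair has simple normal crossings at their generic points. Every point of $D$ lies on a smallest stratum.

The complex $R(X)=R(X,B)$ has one simplex $\sigma_S$ of dimension $\operatorname{codim}S-1$ for each stratum $S$. By adjunction $S$ carries a dlt log Calabi–Yau pair, and $R(S)$ is the link of $\sigma_S$ [Ko, Chapter 4]. The empty complex has dimension $-1$. For a log canonical pair, $R$ is defined on a dlt modification.

**2.1. Known results.** We use the following facts.

**(CN)** $R(X)$ has pure dimension $r$. It is connected if $r\ge1$, and has at most two points if $r=0$ [Ko, 4.37, 4.40]. Applied to all links, this shows that $R^\circ(X)$ is a connected manifold with boundary for $r\ge2$.

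**(RH)** $H^i(R(X),\mathbb Q)=0$ for $0<i<r$ [KX, Theorem 2].

**(BI)** The cone over $R(X)$ is the space of quasi-monomial valuations of log discrepancy zero. Crepant birational maps identify these cones piecewise linearly [dFKX].

**(BM)** There are a crepant birational log Calabi–Yau pair $(\bar X,\bar B)$ and a contraction $\bar X\to T$ with the following properties [KX, Theorem 49]:

- $\lfloor\bar B\rfloor$ is the support of an effective divisor that is ample over $T$;
- every log canonical centre dominates $T$;
- the map $\bar X\dashrightarrow X$ is an open immersion on $\bar X\setminus\lfloor\bar B\rfloor$.

**(EX)** Suppose that $a(P)\le1$ and that the centre of $P$ lies in $\operatorname{Sing}X$. Then there is a projective birational morphism $V\to X$, with $V$ $\mathbb Q$-factorial, whose only exceptional divisor is $P$ [BCHM, 1.4.3]. It is an isomorphism over the smooth locus. Hence the crepant pair on $V$ is dlt and has the same dual complex.

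**(FG)** The smooth locus of a projective klt pair with nef and big anti-log-canonical divisor has finite fundamental group [Br].

**(LT)** Let $V$ be a smooth connected variety of dimension at least three, and $\phi\colon V\to\mathbb P^N$ a quasi-finite morphism. For a general hyperplane $H$, the inclusion $\phi^{-1}(H)\subset V$ is bijective on $\pi_0$ and $\pi_1$. For an arbitrary hyperplane the same holds for $\phi^{-1}(H_\delta)$, where $H_\delta$ is a sufficiently small metric neighbourhood of $H$ [GM, Part II, 1.2].

For the rest of this section $r\ge2$.

**2.2. Definition.** A stratum is *small* if its regularity is at most one. Equivalently, its open simplex lies in $R^\circ(X)$. Let $\Gamma=\Gamma(X)$ be the union of the small strata. It is connected because $R^\circ(X)$ is.

Let $\mathcal E\to R^\circ(X)$ be a covering. For a small stratum $S$, let $\mathcal E_S$ be the set of lifts of the open simplex $\sigma_S$. An inclusion $S_1\subset S$ gives a bijection $\mathcal E_{S_1}\to\mathcal E_S$. These bijections glue the spaces $S\times\mathcal E_S$ to a Zariski locally trivial covering $\Gamma_{\mathcal E}\to\Gamma$. Its sections correspond to the sections of $\mathcal E$.

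A *realization* of a finite covering $\mathcal E$ is a quasi-étale cover of $X$ that is étale along $\Gamma$, together with an isomorphism between its restriction to $\Gamma$ and $\Gamma_{\mathcal E}$.

**2.3. Lemma.** *Let $X'\to X$ be a quasi-étale cover. The pulled back pair is dlt, and the preimage of a stratum is a disjoint union of strata. If the cover is Galois with group $G$, then $R(X)=R(X')/G$. If moreover $G$ acts freely on $R^\circ(X')$, then $X'/H$ realizes $R^\circ(X')/H$ for every subgroup $H\subset G$.*

*Proof.* The log canonical centres of $X'$ are the components of the preimages of the strata of $X$. The cover is étale at their generic points, so $X'$ is dlt. If two components over one stratum met, they would meet along a stratum, and this contradicts étaleness at its generic point. Each simplex of $R(X')$ maps isomorphically onto a simplex of $R(X)$. This gives the quotient statement. It also shows that an element of $G$ preserving a simplex fixes it pointwise.

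Suppose that $G$ acts freely on $R^\circ(X')$. Then it acts freely on the set of small strata. An element fixing a point of $\Gamma(X')$ preserves the smallest stratum through that point, so it is trivial. Thus the cover is étale along $\Gamma$. Over a small stratum $S$ it is a disjoint union of copies of $S$, indexed by the lifts of $\sigma_S$. This description passes to quotients. $\square$

**2.4. Uniqueness Lemma.** *Let $X_2\to X$ realize $\mathcal E$. Let $X_1\to X$ be a cover whose crepant pullback is a dlt pair with effective boundary. Suppose that it is étale along $\Gamma$ and restricts there to $\Gamma_{\mathcal E}$. Then a unique isomorphism $X_1\to X_2$ over $X$ induces the identity of $\Gamma_{\mathcal E}$.*

*Proof.* The normalization $X_{12}$ of $X_1\times_XX_2$ is quasi-étale over $X_1$. So each of its components is a dlt log Calabi–Yau pair of regularity $r$. On each component the preimage of $\Gamma$ is the union of the small strata, which is nonempty and connected.

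The components of $X_{12}$ therefore correspond to the connected components of $\Gamma_{\mathcal E}\times_\Gamma\Gamma_{\mathcal E}$. Those corresponding to the diagonal together have degree one over $X_1$ and over $X_2$. They form the graph of the required isomorphism, and no other union of components can do so. $\square$

**2.5. Lemma.** *Assume the Covering Theorem in dimension $\dim X$. Then a realization over $X$ is unramified along every divisor $P$ with $a(P)\le1$. Its normalized pullback to any crepant dlt model, including $X$ itself, is étale outside a subset of codimension at least three.*

*Proof.* It suffices to treat the universal covering. If the centre of $P$ meets the smooth locus, there is nothing to prove. Otherwise extract $P$ by (EX), and apply the Covering Theorem on $V$. The Stein factorization of the resulting cover is a quasi-étale Galois cover of $X$ with the same dual complex. By Lemmas 2.3 and 2.4 it is the given realization. So that realization is unramified along $P$.

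Every divisor on a crepant dlt model has $a\le1$. At a point of codimension two the model has a rational surface singularity, and the curves of its minimal resolution also have $a\le1$. By purity of the branch locus, the cover is étale over this resolution. The exceptional fibre is a tree of rational curves, so the cover is trivial near it. Hence the cover is étale at the given point. $\square$

Let $S$ be a stratum that is not small. Then $R^\circ(S)$ lies in $R^\circ(X)$ as part of the link of $\sigma_S$, so $\mathcal E$ restricts to a covering $\mathcal E|_S$ of $R^\circ(S)$. If the Covering Theorem holds for $S$, each connected component of $\mathcal E|_S$ is finite and has a realization. Let $E_S\to S$ be the disjoint union of these realizations. For a small stratum put $E_S=S\times\mathcal E_S$.

**2.6. Inductive Proposition.** *Assume the Covering Theorem in dimensions less than $\dim X$. There is a closed subset $\Xi\subset D\setminus\Gamma$, of codimension at least four in $X$, with the following properties.*

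1. *For every covering $\mathcal E\to R^\circ(X)$, the spaces $E_S$ glue to a covering $E\to D\setminus\Xi$ that extends $\Gamma_{\mathcal E}$.*
2. *If $\pi\colon X'\to X$ is a Galois realization of $\mathcal E$, then $\pi^{-1}(S)=E_S$ for every stratum $S$, and $\pi$ is étale along $D\setminus\Xi$.*

*Proof.* On each stratum that is not small, take the realization of the universal covering. Let $\Xi$ be the union of their branch loci. By Lemma 2.5 it has the stated codimension, and by definition it misses $\Gamma$.

Let $S_1\subset S$ be strata. The reduced preimage of $S_1$ in $E_S$ is a disjoint union of strata, each of which is dlt and crepant over $S_1$ by adjunction. If $S_1$ is small, this preimage is $E_{S_1}$ by definition. Otherwise Lemma 2.4 identifies it with $E_{S_1}$. Uniqueness makes the identifications compatible with chains of strata, which proves (1).

The same argument gives $\pi^{-1}(S)=E_S$ in (2). The Galois group therefore acts freely over $D\setminus\Xi$. $\square$

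## 3. Local coverings

The double cover $w^2=x-y^2$ of the plane splits over the punctured line $\{x=0,\ y\ne0\}$, although its branch curve meets that line. So the restriction of a cover to a divisor does not detect branching locally. It does so in the presence of enough positivity.

**3.1. Purity Lemma.** *Let $g\colon Y\to T$ be a projective contraction of normal quasi-projective varieties. Let $\Theta$ be an effective Cartier divisor on $Y$ that is semiample and big over $T$. Let $\pi\colon Y'\to Y$ be a Galois cover with group $G$, and let $T^*\subset T$ be the complement of the images of its branch divisors. Assume the following.*

- **(a)** *$T^*\ne\emptyset$. For each branch divisor $P$, the general fibres of $P\to g(P)$ have dimension at least two, and $\Theta$ is big on them.*
- **(b)** *There are a closed subset $\Xi$ of codimension at least four in $Y$ and a $G$-torsor $E$ on $\operatorname{Supp}\Theta\setminus\Xi$ such that, over $T^*$, the cover $\pi$ is étale along $\operatorname{Supp}\Theta\setminus\Xi$ and restricts there to $E$.*

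*Then $\pi$ is quasi-étale.*

*Proof: Reduction to a surface.* Suppose that there is a branch divisor $P$, and choose it with $g(P)$ maximal. Cut $T$ by $\dim g(P)$ general hyperplanes. Then cut $Y$ by general very ample divisors until $\dim Y=3$. Pass to the Stein factorization of $g$ and shrink the base.

By Bertini's theorem the hypotheses and the ramification along $P$ are preserved. Now $\Xi=\emptyset$, the base $T$ is affine, and $T\setminus T^*$ is a single point $t$. The divisor $P$ is a projective surface over $t$ on which $\Theta$ is big.

Replace $\Theta$ by a multiple, so that $\mathcal O(\Theta)$ is globally generated. Let $s$ be the equation of $\Theta$, let $s'$ be a general section, and put
$$H_\varepsilon=\{s+\varepsilon s'=0\}.$$
For small $\varepsilon\neq0$ this is a general member of $|\Theta|$. In particular it is an irreducible normal surface. It crosses $P$ transversally at a point near which $\pi$ extracts a root of an equation of $P$. Hence $\pi$ has no local section on $H_\varepsilon$ near that point. If $\dim T\ge2$, then $H_\varepsilon$ is generically finite over its image in $T$. If $\dim T=1$, it maps onto $T$ with connected fibres.

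Embed $T$ in an affine space with $t$ at the origin. Let $U=T\cap\{|z|<\rho\}$, and call $U\cap\{|z|>\rho/2\}$ the *shell*. The torsor $E$ extends to a neighbourhood of the compact set $\operatorname{Supp}\Theta\cap g^{-1}(\bar U)$. Over the closure of the shell, (b) identifies this extension with $\pi$ on a smaller neighbourhood.

Fix $\rho$, then take $\varepsilon$ small, and put $H=H_\varepsilon\cap g^{-1}(U)$. The extension of $E$ is defined on all of $H$, and it agrees with $\pi$ on the part of $H$ over the shell.

Let $I$ be the normalization of $(Y'|_H\times_HE|_H)/G$. This is a finite cover of $H$ with a section over the shell. We will show that it has a section over $H$. Since $E$ is locally trivial, $\pi$ then has local sections everywhere on $H$, which is a contradiction. Let $H\to H_0$ and $I\to I_0$ be the Stein factorizations over $U$.

*Case $\dim T\ge2$.* Here $H_0$ and $I_0$ are normal Stein surfaces, bimeromorphic to $H$ and $I$. The finite map $I_0\to H_0$ has a section over the shell. Embed $I_0$ as a closed subspace of $H_0\times\mathbb C^k$.

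The section is then given by holomorphic functions on the complement of a compact holomorphically convex subset of $H_0$. These extend to $H_0$ by the Hartogs theorem for normal Stein spaces [BS]. Every component of $H_0$ meets the shell, so the extensions still satisfy the equations of $I_0$. Thus a union of components of $I$ has degree one over $H$. Since $H$ is normal, this union is a section.

*Case $\dim T=1$.* We may assume that $U$ is a disc, and then $H_0=U$. As $\Theta$ is nef and big on a general fibre of $g$, the curve $\{s=s'=0\}$ has a component dominating $T$. At a general point $b$ of this component, $g$ is smooth, and the fibre of $g$, the divisor $\operatorname{Supp}\Theta$ and $\{s'=0\}$ cross normally. Choose $\rho$, before choosing $\varepsilon$, so small that every fibre over $U\setminus\{t\}$ contains such a point $b$.

Inside the fibre of $g$, the equation of $H$ at $b$ has the form $x^m+\varepsilon y=0$. So $H\to U$ is smooth at $b$. Also $I\to H$ is étale over $b$, by (b). The fibres of $H\to U$ are connected and $I\to H$ is finite and open, so every connected component of a fibre of $I\to U$ over $U\setminus\{t\}$ contains a point over $b$.

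It follows that $I_0\to U$ is unramified outside $t$. Its section over the shell, which is an annulus, therefore extends to $U$. The corresponding component of $I$ has smooth connected general fibres. It has degree one over $H$ above the shell, and hence everywhere. $\square$

## 4. Global coverings

*Proof of the Covering Theorem: Strategy.* We use induction on $n=\dim X$; the statement is empty for $n\le2$. So Proposition 2.6 is available for all pairs of dimension $n$.

Take the model $(\bar X,\bar B)\to T$ of (BM). It is klt outside $\lfloor\bar B\rfloor$, because there it is an open subset of the dlt pair $(X,B)$. Let $(Y,B_Y)$ be a $\mathbb Q$-factorial dlt modification of it, with induced contraction $g\colon Y\to T$. Pulling back the relatively ample divisor gives an effective Cartier divisor $\Theta$ on $Y$. It is semiample and big over $T$, and its support is $\lfloor B_Y\rfloor$. All exceptional divisors of $Y\to\bar X$ lie in this support.

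We prove the theorem for $Y$, first when $T$ is a point and then when it is not. Finally we return to $X$.

*Proof of the Covering Theorem: Big case.* Suppose that $T$ is a point. Applying (FG) to $(Y,B_Y-\varepsilon\Theta)$ shows that $\hat G=\pi_1(Y^{\rm sm})$ is finite. Let $\hat Y\to Y$ be the corresponding quasi-étale cover, and $\hat D$ the reduced part of its boundary. The smooth locus of $\hat Y$ is simply connected. We claim that $R^\circ(\hat Y)$ is simply connected too.

Let $\mathcal E$ be its universal covering, and take $E\to\hat D\setminus\Xi$ from Proposition 2.6. A multiple of $\Theta$ defines a morphism $\phi\colon\hat Y\to\mathbb P^N$ with $\hat D=\phi^{-1}(H)$ for a hyperplane $H$. This morphism is quasi-finite outside $\hat D\cup\Lambda$, for some closed subset $\Lambda\supset\operatorname{Sing}\hat Y$ of codimension at least two.

Let $Y_3\subset\hat Y$ be a general three-dimensional complete intersection of very ample divisors. It is normal and it misses $\Xi$. By the first part of (LT), the manifold $W=Y_3\setminus\Lambda$ is simply connected.

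For small $\delta$, the covering $E$ of $\hat D\cap Y_3$ extends to the neighbourhood $N=Y_3\cap\phi^{-1}(H_\delta)$. Put $V=W\setminus\hat D$. By the second part of (LT), its restriction to $V\cap N$ extends to $V$. Gluing gives a covering of $W=V\cup(W\cap N)$, which must be trivial. So $E$ has a section over $W\cap N$. Since $Y_3$ is normal, this section extends to $N$, and in particular it is defined over $\hat D\cap Y_3$.

Let $S$ be a component of $\hat D$. The section over the connected surface $S\cap Y_3$ lies in one component of $E_S$. That component is irreducible and finite over $S$, so its part over $S\cap Y_3$ is connected. Hence it has degree one, and the section extends over $S$.

Every stratum of codimension two meets $Y_3$ and remains connected after $\Xi$ is removed. So the sections over different components of $\hat D$ agree on their intersections. We obtain a section of $E$, hence of $\Gamma_{\mathcal E}$, hence of $\mathcal E$. This proves the claim.

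Let $G_0\subset\hat G$ be the normal subgroup generated by the stabilizers of points of $R^\circ(\hat Y)$. By Armstrong's theorem [Ar], $R^\circ(\hat Y)/G_0$ is simply connected. The group $\hat G/G_0$ acts freely on it. Therefore $\hat Y/G_0\to Y$ is the required cover. $\square$

*Proof of the Covering Theorem: Fibre case.* Suppose that $\dim T>0$. The geometric generic fibre $F$ of $g$ is a dlt log Calabi–Yau pair of dimension less than $n$, over a field isomorphic to $\mathbb C$.

All strata of $Y$ dominate $T$. Hence $R^\circ(Y)$ is the quotient of $R^\circ(F)$ by the absolute Galois group of $\mathbb C(T)$, which acts through a finite group. By induction $\pi_1(R^\circ(F))$ is finite. So $G=\pi_1(R^\circ(Y))$ is finite as well [Ar].

Let $\mathcal E$ be the universal covering of $R^\circ(Y)$, and take $E$ and $\Xi$ from Proposition 2.6. By induction, the pullback of $\mathcal E$ to $R^\circ(F)$ has a realization $F'\to F$. The covering $\Gamma_{\mathcal E}$ and its $G$-action are defined over $\mathbb C(T)$. Lemma 2.4 therefore gives $F'$ a $G$-action and a compatible Galois descent datum. So $F'$ descends to the generic fibre of $g$.

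Let $\pi\colon Y'\to Y$ be the normalization in the descended cover. By Proposition 2.6(2) on $F$ and by uniqueness, $\pi$ restricts to $E$ over the generic point of $T$.

We check the hypotheses of Lemma 3.1. A branch divisor $P$ does not dominate $T$. So it is not a component of $\Theta$, and it is a divisor on $\bar X$. Thus $\Theta$ is big on the general fibres of $P\to g(P)$, and these have dimension at least $\dim F\ge r+1\ge3$. This is (a).

Over $T^*$ the cover is quasi-étale, so there the preimage of each stratum $S$ is normal, as in Lemma 2.3. It agrees generically with $E_S$, so it equals $E_S$ over $T^*$. Thus $G$ acts freely over the part of $\operatorname{Supp}\Theta\setminus\Xi$ above $T^*$, and $\pi$ restricts there to $E$. This is (b).

Hence $\pi$ is quasi-étale. Over each small stratum $S$ it is $S\times\mathcal E_S$, so $R^\circ(Y')=\mathcal E$. $\square$

*Proof of the Covering Theorem: General case.* We now have the required cover $\pi\colon Y'\to Y$, with group $G$. Let $X'$ be the normalization of $X$ in $\mathbb C(Y')$. We first show that $X'\to X$ is quasi-étale.

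Suppose that it ramifies along a prime divisor $P\subset X$. Then $a(P)\le1$, and $P$ is not a divisor on $Y$. By the last property in (BM), the centre $C$ of $P$ on $Y$ lies in a component $S$ of $\lfloor B_Y\rfloor$. The cover $\pi$ is not étale at the generic point of $C$. So $C\subset\operatorname{Sing}Y$, and $C\subset\Xi$ by Proposition 2.6(2). In particular, $\operatorname{codim}C\ge4$ and $S$ is not small.

Let $f\colon V\to Y$ extract $P$, as in (EX). Since $Y$ is $\mathbb Q$-factorial, $-P$ is $f$-ample. Since $C\subset S$, the strict transform $S_V$ is $f$-ample too. It is a crepant dlt model of $S$. By Lemma 2.5, the normalized pullback of $\pi^{-1}(S)=E_S$ to $S_V$ is étale outside a subset of codimension at least four in $V$.

The general fibres of $P\to C$ have dimension at least three. So Lemma 3.1 applies to $f$, to a Cartier multiple of $S_V$, and to the normalization of $V$ in $Y'$. It says that this cover is unramified along $P$, a contradiction.

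Thus $X'$ is quasi-étale over $X$, and it is dlt. By (BI) we may identify $R(X')$ with $R(Y')$ equivariantly. The locus where $G$ does not act freely has codimension at least three, and it is a union of closed simplices of $R(X')$. So $G$ acts freely on $R^\circ(X')$.

Finally, $R^\circ(X')\cap R^\circ(Y')$ is obtained from either manifold by removing a closed subpolyhedron of codimension at least three. This does not change the fundamental group. Hence $R^\circ(X')$ is simply connected. $\square$

## 5. Exceptional points

Let $\mathbf P$ be the Poincaré homology sphere, oriented as the boundary of the negative definite $E_8$ plumbing. We need four results from topology.

- A closed 3-manifold with finite fundamental group is a spherical space form (Perelman; see [MT]). If it is also an integral homology sphere, it is $S^3$ or $\pm\mathbf P$.
- The Ozsváth–Szabó invariant $d$ of integral homology spheres is additive under connected sum and invariant under smooth homology cobordism, and $d(\mathbf P)\ne0$ [OS].
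- Suppose that an integral homology sphere $Q$ bounds a smooth simply connected 4-manifold whose intersection form is definite and not diagonalizable over $\mathbb Z$. Then $Q\#(-Q)$ bounds no smooth contractible 4-manifold (Taubes [Ta, Proposition 1.7]).
- A closed 4-manifold homotopy equivalent to $S^4$ is homeomorphic to it (Freedman [Fr]).

**5.1. Proposition.** *Let $\Sigma$ be a compact connected polyhedron. Suppose that it is a PL 4-manifold without boundary outside a finite set $A$, and that the links of the points of $A$ are closed connected 3-manifolds with finite fundamental group. If $\Sigma\setminus A$ is simply connected and $H_2(\Sigma,\mathbb Q)=0$, then $\Sigma$ is a PL manifold homeomorphic to $S^4$.*

*Proof.* Discard from $A$ the points whose link is $S^3$. Let $W$ be the complement of small open cones around the remaining points. It is a compact simply connected PL 4-manifold, so it is orientable and admits a smooth structure.

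The links are rational homology spheres, so $H_2(W,\mathbb Q)=0$. As $H_1(W,\mathbb Z)=0$, universal coefficients and duality give
$$H_2(W,\partial W;\mathbb Z)=H^2(W,\mathbb Z)=0.$$
Hence $H_1(\partial W,\mathbb Z)=0$, and then $H_2(W,\mathbb Z)=0$. So $\partial W$ consists of $p$ copies of $\mathbf P$ and $q$ copies of $-\mathbf P$.

Suppose that $p+q>0$. Join the $p$ positive components by $p-1$ disjoint arcs, do the same for the negative ones, and remove tubular neighbourhoods of the arcs. If $p$ or $q$ is zero, remove an open ball as well.

Removing an arc between two different boundary components of a 4-manifold changes neither $\pi_1$ nor $H_2$. So we obtain a simply connected smooth homology cobordism between $\#_p\mathbf P$ and $\#_q\mathbf P$. The invariant $d$ gives $p=q$.

Put $Q=\#_p\mathbf P$. Removing one more arc gives a smooth contractible 4-manifold bounded by $Q\#(-Q)$. But $Q$ bounds a simply connected manifold with intersection form $p(-E_8)$. This contradicts Taubes's theorem.

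So $\Sigma$ is a closed simply connected PL 4-manifold with $H_2=0$. It is a homotopy sphere, and Freedman's theorem applies. $\square$

**5.2. Remark.** The smooth structure is essential. By [Fr], $\mathbf P$ bounds a contractible topological 4-manifold. Coning off its boundary gives a space that satisfies the topological hypotheses of Proposition 5.1 and has one singular point.

## 6. Classification in regularity at most four

We replace $(X,B)$ by a dlt modification and write $R=R(X)$.

*Proof of the Main Theorem: $r\le2$.* We use (CN) and (RH). For $r=0$ the complex is one point or two points. For $r=1$ it is a segment or a circle. For $r=2$ it is a compact connected surface with $H^1(R,\mathbb Q)=0$, so it is $S^2$, $\mathbb{RP}^2$ or a disc. All of these are orthogonal quotients of spheres. $\square$

For $r\ge3$, let $X'\to X$ be the cover of Theorem 1.6, with group $G$. Put $R'=R(X')$, so that $R=R'/G$.

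The manifold $R^\circ(X')$ is simply connected, and hence orientable. The link of a simplex of codimension three, multiplied by an open disc, is an open subset of this manifold. So that link is an orientable dual complex of dimension two. By the previous case it is $S^2$ or a disc. Thus $R'$ is a PL manifold with boundary outside its $(r-4)$-skeleton, and this manifold is simply connected.

*Proof of the Main Theorem: $r=3$.* Here $R'$ is a compact simply connected 3-manifold. Its boundary components are spheres, and there is at most one of them because $H^2(R',\mathbb Q)=0$. By Perelman's theorem $R'$ is $S^3$ or a ball.

In the second case replace $R'$ by its double and $G$ by $G\times\mathbb Z/2$. In either case $R$ is the quotient of $S^3$ by a finite PL action. Such an action can be smoothed equivariantly [La], and a smooth action of a finite group on $S^3$ is conjugate to an orthogonal one [DL]. $\square$

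*Proof of the Main Theorem: $r=4$.* The link $L$ of a vertex of $R'$ is a compact connected 3-manifold, and it is the dual complex of a stratum. By the case $r=3$, its universal covering is finite and is $S^3$ or a ball. If $L$ has boundary, it is itself a ball, since a nontrivial finite group cannot act freely on a ball.

So $R'$ is a PL manifold with boundary outside finitely many interior points. The links of these points are closed 3-manifolds with finite fundamental group, and their complement is simply connected.

If $\partial R'=\emptyset$, put $\Sigma=R'$. Then $H_2(\Sigma,\mathbb Q)=0$ by (RH).

Otherwise let $\Sigma$ be the double of $R'$, and replace $G$ by $G\times\mathbb Z/2$. The space $R'$ is an oriented rational homology manifold with boundary. Duality and (RH) give
$$H_1(R',\partial R';\mathbb Q)=H_2(R',\partial R';\mathbb Q)=0.$$
The first vanishing says that $\partial R'$ is connected. By van Kampen's theorem, the complement of the singular points in $\Sigma$ is then simply connected. The second vanishing, together with $H_2(R',\mathbb Q)=0$, gives $H_2(\Sigma,\mathbb Q)=0$.

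In both cases Proposition 5.1 shows that $\Sigma$ is a PL manifold homeomorphic to $S^4$, and $R=\Sigma/G$. $\square$

*Proof of Corollary 1.7.* The condition $H^4(R,\mathbb Q)\ne0$ means that $R^\circ(X)$ is orientable and has no boundary. When $r=\dim X-1$ and $K+B\sim0$, iterated residues of a trivializing form supply the orientation [FMM].

So $\Sigma=R'$, and $G$ preserves its orientation. The links of edges in $R$ and in $R'$ are closed and orientable, hence 2-spheres. The stabilizer of an edge acts freely on its link with quotient $S^2$, so it is trivial. Thus $G$ acts freely outside the vertices. The action is locally linear, because free finite actions on $S^3$ are orthogonal.

If $G$ is trivial, then $R=\Sigma$. Otherwise we use the theorems of Kulkarni [Ku] and Edmonds [Ed]. They show that a nontrivial finite group acting on $S^4$ locally linearly, preserving orientation, and freely outside a finite set, fixes two points and acts freely elsewhere.

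Remove invariant balls around the two fixed points. What remains is a simply connected homology cobordism between two 3-spheres, with a free $G$-action. Its quotient therefore deformation retracts onto either end. Adding back the two cones shows that $R$ is homotopy equivalent to the suspension of $S^3/G$. $\square$

*Proof of Corollary 1.8.* Each component $S$ of $\lfloor B\rfloor$ is a projective dlt log Calabi–Yau pair of regularity at most four. The open star of the corresponding vertex is the open cone over $R(S)$. By the Main Theorem this cone is a finite quotient of a Euclidean space. These stars cover $R(X,B)$. $\square$

## References

[Ar] M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group, Proc. Cambridge Philos. Soc. 64 (1968).

[BS] C. Bănică, O. Stănăşilă, *Algebraic methods in the global theory of complex spaces*, Wiley, 1976.

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).

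[Br] L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, Invent. Math. 226 (2021).

[dFKX] T. de Fernex, J. Kollár, C. Xu, The dual complex of singularities, Adv. Stud. Pure Math. 74 (2017).

[DL] J. Dinkelbach, B. Leeb, Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds, Geom. Topol. 13 (2009).

[Ed] A. Edmonds, Pseudofree group actions on spheres, Proc. Amer. Math. Soc. 138 (2010).

[FMM] S. Filipazzi, M. Mauri, J. Moraga, Index of coregularity zero log Calabi–Yau pairs, Algebra Number Theory 19 (2025).

[Fr] M. Freedman, The topology of four-dimensional manifolds, J. Differential Geom. 17 (1982).

[GM] M. Goresky, R. MacPherson, *Stratified Morse theory*, Springer, 1988.

[Ko] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.

[KX] J. Kollár, C. Xu, The dual complex of Calabi–Yau pairs, Invent. Math. 205 (2016).

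[Ku] R. Kulkarni, Pseudofree actions and Hurwitz's $84(g-1)$ theorem, Math. Ann. 261 (1982).

[La] C. Lange, Equivariant smoothing of piecewise linear manifolds, Math. Proc. Cambridge Philos. Soc. 164 (2018).

[Ma] M. Mauri, The dual complex of log Calabi–Yau pairs on Mori fibre spaces, Adv. Math. 364 (2020).

[MMS] M. Mauri, E. Mazzon, M. Stevenson, On the geometric P=W conjecture, Selecta Math. 28 (2022).

[MM] M. Mauri, J. Moraga, Birational complexity and dual complexes, preprint, 2024.

[Mo] J. Moraga, Cluster type varieties, arXiv:2602.23584.

[MT] J. Morgan, G. Tian, *Ricci flow and the Poincaré conjecture*, Clay Math. Monographs 3, 2007.

[OS] P. Ozsváth, Z. Szabó, Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary, Adv. Math. 173 (2003).

[Sh] V. V. Shokurov, Complements on surfaces, J. Math. Sci. 102 (2000).

[Su] T. Su, Log Calabi–Yau compactifications of relative character varieties, arXiv:2611.39056.

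[Ta] C. H. Taubes, Gauge theory on asymptotically periodic 4-manifolds, J. Differential Geom. 25 (1987).
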